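\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[The Onsager threshold for active scalars]
{Coarse flows and the exact Onsager threshold for active scalars}
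\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which H\"older exponents force conservation of the $L^2$ norm for
the incompressible porous media equation, and more generally for every active
scalar whose multiplier is not odd and has order $s\in[0,\frac12)$. The $L^2$ norm
is conserved in $C^\alpha$ for $\alpha\geq\frac{1+s}{3}$, \emph{the critical exponent
included}. Below this exponent it can follow any smooth positive profile.

The statement at the critical exponent is a property of linear transport. We show
that a $C^\alpha$ scalar carried by a divergence-free $C^\gamma$ field is renormalized
when $\gamma+2\alpha=1$. In particular there is no anomalous dissipation at the
Obukhov--Corrsin exponent in the H\"older scale. Both halves of the proof
transport a small-scale structure by the flow of the coarse-grained velocity, as in
the work of Isett and of Buckmaster, De~Lellis and Sz\'ekelyhidi on the Euler
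equations.
\end{abstract}

\maketitle

\section{Introduction}

Let $\T^d=(\R/2\pi\Z)^d$ with $d\geq2$. A \emph{multiplier of order $s$} will be a smooth
map $m:\R^d\setminus\{0\}\to\C^d$, homogeneous of degree $s$, with
$m(-\xi)=\overline{m(\xi)}$ and $\xi\cdot m(\xi)=0$. We put $m(0)=0$, let $T$ be the
operator with symbol $m$, and consider distributional solutions of
\begin{equation}\label{e:AS}
\partial_t\theta+\dv(\theta u)=0,\qquad u=T\theta .
\end{equation}
The \emph{energy} of $\theta$ is the average $\fint\theta^2(x,t)\,dx$ over the torus.
Our main result is the following dichotomy.

\begin{theorem}\label{t:main}
Let $m$ be a multiplier of order $s\in[0,\frac12)$.
\begin{itemize}
\item[(a)] If $\theta\in L^3\big((0,1);C^{(1+s)/3}(\T^d)\big)$ solves \eqref{e:AS}, then its
energy agrees with a constant for a.e.\ $t$.
\item[(b)] Suppose that $m$ is not odd, that $s<\alpha<\frac{1+s}{3}$ and that
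$e:[0,1]\to(0,\infty)$ is smooth. Then \eqref{e:AS} has a solution
$\theta\in C^\alpha(\T^d\times[0,1])$ with
\[
\fint\theta^2(x,t)\,dx=e(t)\qquad\text{for all }t\in[0,1].
\]
\end{itemize}
\end{theorem}

Since $T$ maps $C^\alpha$ to $C^{\alpha-s}$ for $s<\alpha<1$, the velocity is H\"older
continuous in space in both parts. The basic example is the incompressible porous
media (IPM) equation, for which $m(\xi)=\xi_d\,\xi/|\xi|^2-e_d$ and $s=0$. For this
equation the theorem says that all $C^\alpha$ solutions conserve the energy if and only
if $\alpha\geq\frac13$. Multiplying the symbol by $|\xi|^s$ gives the singular IPM equation
of \cite{FGSV}. Part (a) also covers odd multipliers, such as that of the surface
quasi-geostrophic equation.

The question goes back to Onsager \cite{Onsager}, who predicted the threshold
$\frac13$ for the Euler equations. Conservation above $\frac13$ was proved by Constantin, E
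and Titi \cite{CET}. At the exponent $\frac13$ their method needs some additional decay
at small scales, see \cite{CCFS}. Non-conservative flows were obtained below
$\frac15$ in \cite{IsettBook,BDS}, and below $\frac13$ by Isett \cite{Isett}, see also
\cite{BDSV}, and by Giri and Radu \cite{GR} in the plane. The critical exponent itself
is singled out as a separate problem in the survey \cite{BV}.

For active scalars the argument of \cite{CET} gives conservation strictly above the
threshold; see \cite{IV,AW}. Bounded non-conservative solutions were found in
\cite{CFG,Shvydkoy,Sz}. Isett and Vicol \cite{IV} constructed $C^\alpha$ solutions with
compact support in time for non-odd multipliers of order zero. They reached
$\alpha<\frac19$ in the plane, and $\alpha<\frac1{1+4d}$ in dimension $d$ under a
nondegeneracy condition, and they asked about the remaining range up to $\frac13$.
The closest result to part (b) is due to Zhao. In the appendix of \cite{Zhao} he sketches
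how the method of \cite{GR} gives non-conservative solutions below $\frac13$ for even
multipliers of order zero in dimensions $2$ and $3$. Part (b) goes further in three
respects. The energy is prescribed, so that it can be strictly decreasing. Every non-odd
multiplier in every dimension is allowed. Finally the order may be positive, in which
case the exponent exceeds $\frac13$.

To our knowledge the critical case (a) was not known for any of these equations. It
follows from a theorem on the linear transport equation.

\begin{theorem}\label{t:critical}
Let $I$ be a bounded open interval, $0<\gamma<1$ and $\gamma+2\alpha=1$. Let $u$ and
$\theta$ satisfy $\dv u=0$ and $\partial_t\theta+\dv(\theta u)=0$ in the sense of distributions on
$\T^d\times I$, and assume that
\begin{equation}\label{e:G}
G(t):=\big(1+\|u(t)\|_{C^\gamma}\big)\big(1+\|\theta(t)\|_{C^\alpha}\big)^2\in L^1(I).
\end{equation}
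Then $\partial_t\Psi(\theta)+\dv(\Psi(\theta)u)=0$ for every $\Psi\in C^2(\R)$ with bounded
second derivative.
\end{theorem}

The relation $\gamma+2\alpha=1$ is the Obukhov--Corrsin scaling of passive scalar
turbulence. Drivas, Elgindi, Iyer and Jeong \cite{DEIJ} excluded anomalous dissipation for
$\gamma+2\alpha>1$. Colombo, Crippa and Sorella \cite{CCS} produced it for
$\gamma+2\alpha<1$, in classes with suitable integrability in time. Theorem
\ref{t:critical} decides the case of equality.

\begin{corollary}\label{c:OC}
Let $0<\gamma<1$, $\gamma+2\alpha=1$, and let $u\in L^\infty((0,1);C^\gamma(\T^d))$ be
divergence free. Let $\theta^\nu$ solve
$\partial_t\theta^\nu+u\cdot\nabla\theta^\nu=\nu\Delta\theta^\nu$, and assume that
$\sup_{0<\nu<1}\sup_{0\le t\le1}\|\theta^\nu(t)\|_{C^\alpha}<\infty$. Then
\[
\lim_{\nu\to0}\ \nu\int_0^1\!\!\int_{\T^d}|\nabla\theta^\nu|^2\,dx\,dt=0 .
\]
\end{corollary}

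The proof of Theorem \ref{t:critical} uses the chain rule for scalars and gives no
information on the Euler equations. We also make no claim about the larger Besov
space $B^{1/3}_{3,\infty}$, nor about odd multipliers below the threshold.

\subsection{Coarse flows at the critical exponent}
The idea that we take from \cite{IsettBook,BDS} is the following. A small-scale
structure should be carried by the flow of the regularized velocity, for a time
comparable to the inverse of its gradient. Along this flow the coarse quantities vary
much more slowly than at a fixed point; see also \cite{IsettReg}.

For Theorem \ref{t:critical} the transported structure is a test function. The defect
in the equation for $\Psi(\theta)$ has the form $-\Psi''(\theta)\cD$, with a single
integrable function $\cD$. This is the scalar counterpart of the distribution of Duchon
and Robert \cite{DR}, and the factorization is familiar from \cite{ADM}. We integrate
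$\exp(nr^{-\alpha}\theta)$ against a weight of width $r$ that moves with the velocity
mollified at scale $r$. Over a time $r^{1-\gamma}$ the defect changes the logarithm of this
integral by about $n^2\cD$, while the H\"older bounds only allow a change of order $n$.
Hence $\cD=0$.

There is a probabilistic picture behind this computation, which is not used in the
proof. In the Lagrangian description of \cite{DE}, dissipation is the variance of a
martingale given by the values of the scalar along trajectories. The critical bounds
would make this martingale $\frac12$-H\"older continuous, and Brownian motion is not.

\subsection{The relaxed system and the iteration scheme}
For part (b) it will be enough to treat $d=2$. As in \cite{IV}, we construct smooth
solutions on $\T^2\times\R$ of
\begin{equation}\label{e:relaxed}
\partial_t\theta_q+\dv(\theta_qT\theta_q)=\dv R_q ,
\end{equation}
where the vector field $R_q$ is the \emph{flux error}. Fix $\beta$ with
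$s<\beta<\frac{1+s}3$, so that $\beta<\frac12$, and then $b>1$ so close to $1$ that
\begin{equation}\label{e:b}
\min\{1+sb-\beta(2b+1),\ 1-2\beta b\}\geq10(b-1).
\end{equation}
In particular $b<\frac{11}{10}$. Given a large number $\lambda_0$, set
\[
\lambda_q=\lambda_0^{b^q},\qquad \delta_q=\lambda_q^{-2\beta},\qquad
\sigma_q=\lambda_q^{-(b-1)^2},\qquad \kappa_q=\lceil\sigma_q\lambda_{q+1}\rceil .
\]
The waves added to $\theta_q$ have amplitude $\delta_{q+1}^{1/2}$ and frequency $\kappa_q$.
The small factor $\sigma_q$ absorbs constants and logarithms. With $\|\cdot\|_0$ denoting the
supremum norm in space and time, the inductive hypotheses are
\begin{gather}
\fint\theta_q\,dx=0,\qquad \hat\theta_q(\zeta,t)=0\ \text{ and }\ \hat R_q(\zeta,t)=0
\quad\text{for }|\zeta|>\lambda_q,\label{e:I1}\\
\|\nabla\theta_q\|_0\leq\delta_q^{1/2}\lambda_q,\label{e:I2}\\
\|R_q\|_0\leq\sigma_q^2\delta_{q+1}\kappa_q^s,\label{e:I3}\\
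c_0\delta_{q+1}\leq e(t)-\fint\theta_q^2(x,t)\,dx\leq\delta_{q+1}.\label{e:I4}
\end{gather}

Each step has two parts, following the Newton--Nash method of \cite{GR}. First we add a
solution of the linearized equation, which replaces $R_q$ by a flux that points in one
direction at a time. Then we cancel this flux by waves whose phases are transported by
the coarse flow.

\subsection{Ingredients of the construction}
The temporal oscillations that separate the waves come from \cite{GR}, and the gluing of
local solutions from \cite{Isett}. The expansion of $T$ on a wave and the cancellation of
self-interactions come from \cite{IV}. Travelling profiles and a Picard iteration for the
energy were used by Du, Li and Ye \cite{DLY} for the planar Euler equations. We
combine these tools with the following observations.
\begin{itemize}
\item[(i)] The linearized equation lifts to vector potentials. All perturbations are
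written as divergences, and no inverse of the divergence is needed.
\item[(ii)] The squares of the amplitudes, the linear correction and the energy balance
are found together from one affine contraction. It produces its own bounds along the
flow, so no material derivative of $R_q$ appears among the hypotheses.
\item[(iii)] The whole step is performed with $T$ cut off above the frequency of the new
waves. For $s>0$ this removes the loss of derivatives in the linearized equation.
\end{itemize}

\subsection{The iteration proposition and the proof of Theorem \ref{t:main}}

\begin{proposition}\label{p:iterate}
Let $d=2$, let $m$ be a non-odd multiplier of order $s\in[0,\frac12)$, let $\beta,b$ be as
above and $0<c_0\leq\frac14$. There is a constant $C$ such that the following holds for all
sufficiently large $\lambda_0$. If $e\in C^\infty(\R)$ satisfies
$c_0\delta_1\leq e\leq\delta_1$ and $|e'|\leq1$, then there are smooth solutions
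$(\theta_q,R_q)$ of \eqref{e:relaxed}, with $(\theta_0,R_0)=(0,0)$, which satisfy
\eqref{e:I1}--\eqref{e:I4} and
\begin{equation}\label{e:increment}
\|\theta_{q+1}-\theta_q\|_0+\kappa_q^{-1}\|\nabla(\theta_{q+1}-\theta_q)\|_0
\leq C\delta_{q+1}^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:main}]
For (a) take $\alpha=\frac{1+s}3$ and $\gamma=\alpha-s\in(0,1)$. Then $\gamma+2\alpha=1$
and $\|u(t)\|_{C^\gamma}\leq C\|\theta(t)\|_{C^\alpha}$, so \eqref{e:G} holds. It remains to
apply Theorem \ref{t:critical} with $\Psi(\theta)=\theta^2$.

For (b) assume first that $d=2$, and choose $\beta\in(\alpha,\frac{1+s}3)$. Extend $e$ to a
smooth positive function on $\R$ which is constant near $\pm\infty$, and let
$c_0=\min\{\frac14,\min e/\max e\}$. The equation is invariant under
$\theta\mapsto A\theta(x,At)$, which replaces $e(t)$ by $A^2e(At)$. If $A^2=\delta_1/\max e$ and
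$\lambda_0$ is large, the new profile satisfies the assumptions of Proposition
\ref{p:iterate}, and it suffices to realize this profile.

By \eqref{e:increment} and interpolation,
$\|\theta_{q+1}(t)-\theta_q(t)\|_{C^\alpha}\leq C\lambda_{q+1}^{\alpha-\beta}$. Hence $\theta_q$
converges in $C^\alpha(\T^2)$ and $T\theta_q$ converges in $C^{\alpha-s}(\T^2)$, uniformly in
time. Moreover $\|R_q\|_0\leq\lambda_{q+1}^{s-2\beta}\to0$. The limit $\theta$ therefore
solves \eqref{e:AS}, and \eqref{e:I4} shows that its energy is $e$. For the spatial
mollification $\theta_\eps$, the equation and Proposition \ref{p:CET} give
$\|\partial_t\theta_\eps\|_0\leq C\eps^{\alpha-1}$, while
$\|\theta-\theta_\eps\|_0\leq C\eps^\alpha$. Taking $\eps=|t-t'|$ we see that $\theta$ is also
$C^\alpha$ in time.

Now let $d\geq3$. The even part of $m$ is $\re m$. By homogeneity and continuity there are
$k,k'\in\Z^d$ with $k'\cdot\re m(k)\neq0$. They are linearly independent, because
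$k\cdot\re m(k)=0$. Let $\mathsf K$ be the $2\times d$ matrix with rows $k,k'$. Then
$\tilde m(\zeta)=\mathsf K\,m(\mathsf K^T\zeta)$ is a multiplier of order $s$ in the plane, and
$\re\tilde m(1,0)\neq0$. If $\vartheta$ solves \eqref{e:AS} for $\tilde m$, then
$\theta(x,t)=\vartheta(\mathsf Kx,t)$ solves it for $m$. Since $\mathsf K:\T^d\to\T^2$ is a
surjective homomorphism, it preserves averages, so $\theta$ and $\vartheta$ have the same
energy.
\end{proof}

\subsection{Plan of the paper}
Section \ref{s:critical} proves Theorem \ref{t:critical} and Corollary \ref{c:OC}. It is
independent of the later sections and has its own notation. Section \ref{s:prelim} sets up
the linear theory, and Section \ref{s:step} defines $(\theta_{q+1},R_{q+1})$. The
perturbation, the energy and the new flux error are estimated in Sections \ref{s:pert},
\ref{s:energy} and \ref{s:flux}. Proposition \ref{p:iterate} is proved in Section
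\ref{s:conclusion}. Standard estimates are gathered in the appendices.

\section{Conservation at the critical exponent}\label{s:critical}

Write $U(t)=\|u(t)\|_{C^\gamma}$ and $V(t)=\|\theta(t)\|_{C^\alpha}$, so that
$G=(1+U)(1+V)^2$. We regard functions on $\T^d$ as periodic functions on $\R^d$. A subscript
$\eps$ or $r$ on $u$ or $\theta$ denotes mollification in space, as in Appendix \ref{s:CET}.
In this section $C$ depends only on $d$, $\gamma$ and fixed auxiliary functions.

\subsection{The defect}
Put $Q_\eps=(u\theta)_\eps-u_\eps\theta_\eps$ and $\cD_\eps=-Q_\eps\cdot\nabla\theta_\eps$. Then
\begin{equation}\label{e:moll}
\partial_t\theta_\eps+u_\eps\cdot\nabla\theta_\eps=-\dv Q_\eps .
\end{equation}
Since $u\theta\in L^1$, we may take $\theta_\eps$ to be absolutely continuous in time with
values in every $C^N(\T^d)$. By Proposition \ref{p:CET} and $\gamma+2\alpha=1$, for a.e.\ $t$,
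\begin{equation}\label{e:Q}
|Q_\eps|+\eps|\nabla Q_\eps|\leq CUV\eps^{\gamma+\alpha},\qquad|\cD_\eps|\leq CUV^2\leq CG .
\end{equation}
Fix a sequence $\eps\to0$ along which $\cD_\eps/G$ converges weakly$^*$ in
$L^\infty(\T^d\times I)$, and call the limit $\cD/G$. Thus $|\cD|\leq CG$. By \eqref{e:moll},
\[
\partial_t\Psi(\theta_\eps)+\dv\big(\Psi(\theta_\eps)u_\eps+\Psi'(\theta_\eps)Q_\eps\big)
=-\Psi''(\theta_\eps)\cD_\eps .
\]
The function $\Psi$ grows at most quadratically, and $\Psi''(\theta_\eps)G\to\Psi''(\theta)G$ in
$L^1$. Using $G$ as a majorant we can pass to the limit:
\[
\partial_t\Psi(\theta)+\dv(\Psi(\theta)u)=-\Psi''(\theta)\cD .
\]
So Theorem \ref{t:critical} amounts to the claim that $\cD=0$.

\subsection{Averages along the coarse flow}
Let $\rho(y)=\langle y\rangle^{2\alpha}$, where $\langle y\rangle=(1+|y|^2)^{1/2}$. The relevant
properties of this weight are that it grows faster than $|y|^\alpha$, and that
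\begin{equation}\label{e:rho}
\langle y\rangle^\gamma|\nabla\rho(y)|\leq C\langle y\rangle^{\gamma+2\alpha-1}=C .
\end{equation}
Fix also $\phi\in C_c^\infty((0,1))$ with $\phi\geq0$ and $\int\phi=1$.

Given $0<r<1$, set $\tau=r^{2\alpha}=r^{1-\gamma}$. For $x_0\in\R^d$ and
$[t_0,t_0+\tau]\subset I$, let $X(t)$ be the solution of
\[
\dot X=u_r(X,t),\qquad X(t_0)=x_0 .
\]
We write $t_h=t_0+h\tau$ and $y=(x-X(t))/r$.

\begin{lemma}\label{l:average}
Let $n\geq1$. For a.e.\ $t\in(t_0,t_0+\tau)$ there is a probability density $\omega(\cdot,t)$ on
$\R^d$ such that
\begin{gather}
\omega(x,t)\leq r^{-d}e^{Cn(1+V(t))^2}e^{-\rho(y)/2},\label{e:omega}\\
\Big|\int_0^1\phi(h)\int_{\R^d}\cD(x,t_h)\,\omega(x,t_h)\,dx\,dh\Big|
\leq\frac Cn\int_0^1G(t_h)\,dh .\label{e:small}
\end{gather}
\end{lemma}

\begin{proof}
Let $c(t)=\theta_r(X(t),t)$. By \eqref{e:moll} and \eqref{e:Q} at scale $r$,
\begin{equation}\label{e:cdot}
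r^{-\alpha}|\dot c|=r^{-\alpha}|\dv Q_r(X,t)|\leq CUV/\tau .
\end{equation}
For $\eps\leq r$ define
\[
f_\eps(x,t)=\exp\Big(n\big[r^{-\alpha}(\theta_\eps(x,t)-c(t))-\rho(y)\big]\Big),\qquad
J_\eps(t)=r^{-d}\int_{\R^d}f_\eps\,dx ,
\]
and let $\omega_\eps=f_\eps/(r^dJ_\eps)$. The H\"older bounds give
\begin{equation}\label{e:osc}
|\theta_\eps(x,t)-c(t)|\leq CVr^\alpha\langle y\rangle^\alpha,\qquad
|u_\eps(x,t)-\dot X(t)|\leq CUr^\gamma\langle y\rangle^\gamma .
\end{equation}
Since $CV\langle y\rangle^\alpha\leq\frac12\rho(y)+CV^2$, we have
$f_\eps\leq e^{CnV^2}e^{-\rho(y)/2}$. Also $f_\eps\geq e^{-Cn(1+V)}$ for $|y|\leq1$. Therefore
\begin{equation}\label{e:logJ}
|\log J_\eps|\leq Cn(1+V)^2\leq CnG ,
\end{equation}
and $\omega_\eps$ satisfies \eqref{e:omega}.

For fixed $\eps$ the function $J_\eps$ is positive and absolutely continuous on
$[t_0,t_0+\tau]$, and $f_\eps$ decays rapidly in $x$. Evaluating $\nabla\rho$ at $y$, we have
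\begin{align*}
\partial_tf_\eps&=nf_\eps\big[-r^{-\alpha}(u_\eps\cdot\nabla\theta_\eps+\dv Q_\eps+\dot c)
+r^{-1}\dot X\cdot\nabla\rho\big],\\
\nabla f_\eps&=nf_\eps\big[r^{-\alpha}\nabla\theta_\eps-r^{-1}\nabla\rho\big].
\end{align*}
Integrate the first identity in $x$. We use the second one twice: in
$\int u_\eps\cdot\nabla f_\eps=0$, and in $-\int f_\eps\dv Q_\eps=\int Q_\eps\cdot\nabla f_\eps$. The
result is
\begin{align*}
\frac d{dt}\log J_\eps={}&-\frac{n^2}{r^{2\alpha}}\int\cD_\eps\,\omega_\eps\,dx
-\frac nr\int(u_\eps-\dot X)\cdot\nabla\rho\;\omega_\eps\,dx\\
&-\frac n{r^\alpha}\,\dot c-\frac{n^2}{r^{1+\alpha}}\int Q_\eps\cdot\nabla\rho\;\omega_\eps\,dx .
\end{align*}
By \eqref{e:rho}, \eqref{e:osc} and \eqref{e:cdot}, the second and third terms are bounded by
$CnG/\tau$. By \eqref{e:Q} the last one is bounded by $Cn^2(\eps/r)^{\gamma+\alpha}G/\tau$.
Hence, for a.e.\ $h\in(0,1)$ and at time $t_h$,
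\[
\Big|\frac d{dh}\log J_\eps(t_h)+n^2\int\cD_\eps\,\omega_\eps\,dx\Big|
\leq C\big(n+n^2(\eps/r)^{\gamma+\alpha}\big)G .
\]
We multiply by $\phi(h)$, integrate, move the derivative onto $\phi$ and use \eqref{e:logJ}:
\begin{equation}\label{e:smalleps}
\Big|\int_0^1\phi(h)\int(\cD_\eps\,\omega_\eps)(x,t_h)\,dx\,dh\Big|
\leq C\Big(\frac1n+\Big(\frac\eps r\Big)^{\gamma+\alpha}\Big)\int_0^1G(t_h)\,dh .
\end{equation}

Define $\omega$ as $\omega_\eps$, with $\theta$ in place of $\theta_\eps$. For a.e.\ $t$,
dominated convergence gives $\omega_\eps(\cdot,t)\to\omega(\cdot,t)$ in $L^1(\R^d)$. As these are
probability densities and $G\in L^1$, it follows that $G\omega_\eps\to G\omega$ in
$L^1(\R^d\times(t_0,t_0+\tau))$. Together with the weak$^*$ convergence of $\cD_\eps/G$, this
turns \eqref{e:smalleps} into \eqref{e:small}.
\end{proof}

\subsection{Proof of Theorem \ref{t:critical}}
Fix an interval $I'\Subset I$ and numbers $n,K\geq1$, and take $r$ small. We compare
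$\cD(x_0,t_0)$ with the average in \eqref{e:small}. At times where $V\leq K$ we use
\eqref{e:omega}, and at the other times we use $|\cD|\leq CG$. For a.e.\
$(x_0,t_0)\in\T^d\times I'$ this gives
\begin{multline}\label{e:three}
|\cD(x_0,t_0)|\leq\frac Cn\int_0^1G(t_h)\,dh
+C\int_0^1\big(G(t_h)+G(t_0)\big)\mathbf 1_{\{V(t_h)>K\}}\,dh\\
+Ce^{Cn(1+K)^2}\int_0^1\!\!\int_{\R^d}|\cD\circ\Theta_{r,h,y}-\cD|(x_0,t_0)\,e^{-\rho(y)/2}\,dy\,dh ,
\end{multline}
where $\Theta_{r,h,y}(x_0,t_0)=(X(t_h)+ry,\,t_h)$.

Because $\dv u_r=0$, the map $\Theta_{r,h,y}$ is injective and preserves Lebesgue measure.
Because $|X(t_h)-x_0|\leq\int_{t_0}^{t_0+\tau}U\,dt$, it tends uniformly to the identity as
$r\to0$, for fixed $h$ and $y$. Approximating $\cD$ in $L^1$ by continuous functions, we
deduce
\[
\lim_{r\to0}\|\cD\circ\Theta_{r,h,y}-\cD\|_{L^1(\T^d\times I')}=0 .
\]
These norms are at most $2\|\cD\|_{L^1}$. So the last term of \eqref{e:three} tends to zero
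in $L^1(\T^d\times I')$, by dominated convergence in $(h,y)$. In the second term we may
replace $G(t_0)$ by $G(t_h)$ in the limit, by continuity of translations in $L^1$. Thus
\[
\|\cD\|_{L^1(\T^d\times I')}\leq\frac Cn\int_IG\,dt+C\int_{\{V>K\}}G\,dt .
\]
Letting $n\to\infty$ and $K\to\infty$ we conclude that $\cD=0$. \qed

\begin{proof}[Proof of Corollary \ref{c:OC}]
The equation bounds $\partial_t\theta^\nu$ in $L^\infty_tW^{-2,\infty}_x$. Together with the
$C^\alpha$ bound, this makes the family equicontinuous on $\T^d\times[0,1]$. So every sequence
$\nu\to0$ has a subsequence along which $\theta^\nu$ converges uniformly. The limit $\theta$
solves the transport equation and lies in $L^\infty_tC^\alpha_x$. Its $L^2$ norm is continuous
in time, hence constant on $[0,1]$ by Theorem \ref{t:critical}. Along the subsequence,
\[
2\nu\int_0^1\|\nabla\theta^\nu\|_{L^2}^2\,dt
=\|\theta^\nu(0)\|_{L^2}^2-\|\theta^\nu(1)\|_{L^2}^2\to0 .\qedhere
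\]
\end{proof}

\section{Preliminaries}\label{s:prelim}

From now on $d=2$, and $(\theta_q,R_q)$ is a smooth solution of \eqref{e:relaxed}
satisfying \eqref{e:I1}--\eqref{e:I4}. We abbreviate
\[
\lambda=\lambda_q,\quad\Lambda=\lambda_{q+1},\quad\delta=\delta_{q+1},\quad
\sigma=\sigma_q,\quad\kappa=\kappa_q ,
\]
and measure spatial derivatives at the frequency $\lambda$:
\begin{equation}\label{e:norm}
\|f\|_N=\sum_{j=0}^N\lambda^{-j}\|\nabla^jf\|_0 .
\end{equation}
Estimates containing $N$ are asserted for every integer $N\geq0$. The constants in $\lesssim$
and $O(\cdot)$ may depend on $m,\beta,b,c_0$ and $N$, but not on $q$, $\lambda_0$ or $e$. Only
finitely many of them are eventually used, and $\lambda_0$ is taken large compared with those.
Note that $\|fg\|_N\lesssim\|f\|_N\|g\|_N$ and $\|\nabla f\|_N\lesssim\lambda\|f\|_{N+1}$.

\subsection{Relations among the parameters}
We have $\sigma\Lambda\leq\kappa\leq2\sigma\Lambda\leq\Lambda$. Comparing powers of $\lambda$ and
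using \eqref{e:b}, we find
\begin{gather}
\delta^2/\delta_q=\sigma^{-2\beta}\delta_{q+2}\leq\sigma^{-1}\delta_{q+2},\label{e:P1}\\
\delta\lambda/\kappa\leq\sigma^{-1}\lambda^{-(b-1)(1-2\beta b)}\delta_{q+2}
\leq\sigma^9\delta_{q+2},\label{e:P2}\\
\delta_q^{1/2}\delta^{1/2}\lambda\Lambda^{s-1}
=\lambda^{-(b-1)(1+sb-\beta(2b+1))}\delta_{q+2}\lambda_{q+2}^s
\leq\sigma^{10}\delta_{q+2}\lambda_{q+2}^s,\label{e:P3}\\
\kappa^s\delta_q^{1/2}\delta\lambda\geq\sigma^s\lambda^{1+sb-\beta(2b+1)}\geq\sigma .\label{e:P4}
\end{gather}
In particular $\lambda/\kappa\leq\sigma^9$. We also fix an integer $\Gamma\geq 2$, depending only
on $b$, so large that
\begin{equation}\label{e:Gamma}
\sigma^{\Gamma-1}\lambda^2\leq\sigma^4\delta_{q+2}.
\end{equation}

\subsection{Truncation and normalization}
Let $p\in C_c^\infty(B_{1/2})$ be real, even and equal to $1$ on $B_{1/4}$. Let $P$ be the
operator with symbol $p(\zeta/\Lambda)$, and put
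\[
\cT=\kappa^{-s}TP .
\]
Then $\cT f$ is divergence free. Since $\Lambda^s\log\Lambda\lesssim\sigma^{-1}\kappa^s$,
Proposition \ref{p:mult} gives
\begin{equation}\label{e:T}
\|\cT f\|_N\lesssim\sigma^{-1}\|f\|_N .
\end{equation}
Until Section \ref{s:conclusion} we use $\kappa^st$ as the time variable, and continue to call
it $t$. Let $\theta=\theta_q$, $u=\cT\theta$ and $R=\kappa^{-s}R_q$. As $P\theta=\theta$, equation
\eqref{e:relaxed} becomes
\begin{equation}\label{e:trunc}
\partial_t\theta+\dv(\theta\,\cT\theta)=\dv R ,
\end{equation}
and now $|e'|\leq\kappa^{-s}$. Define
\[
M=\delta_q^{1/2}\lambda,\qquad\tau=\frac{\sigma^3}M,\qquad\mu=\frac1{\sigma\tau},
\]
together with
\[
D_t=\partial_t+u\cdot\nabla,\qquad\tn f_N=\|f\|_N+\tau\|D_tf\|_N .
\]
Both $\theta$ and $u$ have zero average. Hence \eqref{e:I1}--\eqref{e:I3}, Bernstein's
inequality and \eqref{e:T} yield
\begin{equation}\label{e:old}
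\begin{gathered}
\|\theta\|_N+\|\nabla\theta\|_N\lesssim M,\qquad\|R\|_N\lesssim\sigma^2\delta,\\
\|u\|_N+\|\nabla u\|_N\lesssim\sigma^{-1}M=\sigma^2/\tau .
\end{gathered}
\end{equation}

\subsection{The linearized operator}
Let $\cT^1,\cT^2$ be the components of $\cT$. For a vector field $z$ set
\begin{equation}\label{e:L}
(Lz)^j=D_tz^j-z^i\partial_iu^j+(\cT^iz^j-\cT^jz^i)\,\partial_i\theta ,
\end{equation}
with summation over $i$. By \eqref{e:T} and \eqref{e:old},
\begin{equation}\label{e:Llower}
\|Lz-D_tz\|_N\lesssim\sigma^2\tau^{-1}\|z\|_N .
\end{equation}

\begin{lemma}\label{l:lift}
If $(\theta,R)$ is any smooth solution of \eqref{e:trunc} and $w=\dv z$, then
$(\theta+w,\ R+Lz+w\,\cT w)$ also solves \eqref{e:trunc}.
\end{lemma}

\begin{proof}
We must check that $\dv Lz=D_tw+\cT w\cdot\nabla\theta$. Since $\dv u=0$, the first two terms of
\eqref{e:L} have divergence $D_tw$. Since $\partial_j\cT^j=0$, the last term has divergence
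\[
(\cT^iw)\,\partial_i\theta+(\cT^iz^j-\cT^jz^i)\,\partial_i\partial_j\theta ,
\]
and the second summand vanishes by antisymmetry.
\end{proof}

Choose $\chi\in C_c^\infty((-1,1))$ with $\sum_{l\in\Z}\chi^2(t-l)=1$. Choose a smooth $\eta$
with $\eta=1$ on $(-\infty,1]$ and $\eta=0$ on $[2,\infty)$. Put $\chi_l(t)=\chi(t/\tau-l)$ and
$\eta_l(t)=\eta(t/\tau-l)$. Given a smooth vector field $H$, let $z_l$ be the solution of
\[
Lz_l=-\chi_l^2H\quad\text{for }t\leq(l+2)\tau,\qquad z_l=0\quad\text{for }t\leq(l-1)\tau ,
\]
provided by Proposition \ref{p:transport}. Define
\[
\cZ H=\sum_l\eta_lz_l,\qquad\cG H=\sum_l\eta_l'z_l .
\]
These operators are linear. As $\eta_l\chi_l=\chi_l$, they satisfy
\begin{equation}\label{e:ZG}
L\cZ H=-H+\cG H .
\end{equation}

\begin{lemma}\label{l:ZG}
We have
\begin{equation}\label{e:ZGest}
\tn{\cZ H}_N\lesssim\tau\|H\|_N,\qquad\tn{\cG H}_N\lesssim\|H\|_N .
\end{equation}
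Moreover, fix $k\in\Z^2$ and a smooth $2\pi$-periodic function $f$ with zero average. Then,
with a constant depending also on $f$ and $k$,
\begin{equation}\label{e:gain}
\tn{\cG\big(f(\mu t+k\cdot x)A\big)}_N\lesssim\sigma\tn A_N .
\end{equation}
\end{lemma}

\begin{proof}
Proposition \ref{p:transport} and \eqref{e:Llower} give $\|z_l\|_N\lesssim\tau\|H\|_N$, and the
equation then gives $\|D_tz_l\|_N\lesssim\|H\|_N$. At most three indices $l$ contribute at
each time, so \eqref{e:ZGest} follows. On the support of $\eta_l'$ we have $Lz_l=0$, and
\eqref{e:Llower} yields the more precise bound
\begin{equation}\label{e:Gz}
\tn{\cG H}_N\lesssim\tau^{-1}\sup_l\|z_l\|_N .
\end{equation}

Now let $H=fA$, and let $f_1$ be a periodic primitive of $f$. Both functions are evaluated at
$\mu t+k\cdot x$. The field $y_l=-\mu^{-1}f_1\chi_l^2A$ satisfies
$\|y_l\|_N\lesssim\sigma\tau\|A\|_N$ and
\[
L(y_l-z_l)=-\mu^{-1}(u\cdot k)f\chi_l^2A-\mu^{-1}f_1D_t(\chi_l^2A)+(L-D_t)y_l .
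\]
By \eqref{e:old} and \eqref{e:Llower}, the norm $\|\cdot\|_N$ of the right-hand side is
$O(\sigma\tn A_N)$. Since $y_l-z_l$ vanishes at $t=(l-1)\tau$, Proposition \ref{p:transport}
gives $\|z_l\|_N\lesssim\sigma\tau\tn A_N$. We conclude by \eqref{e:Gz}.
\end{proof}

\section{The inductive step}\label{s:step}

\subsection{Directions, flows and profiles}
The set $\{\re m\neq0\}$ is a nonempty open cone, so it contains linearly independent
$k_1,k_2\in\Z^2$. Put $k_0=k_1$ and $v_j=2\re m(k_j)$ for $j=0,1,2$. As $v_j$ is nonzero and
orthogonal to $k_j$, the vectors $v_1,v_2$ form a basis. Let $v^1,v^2$ be the dual basis. The
waves with $j=1,2$ will cancel the flux error, and those with $j=0$ will supply the energy.

Let $\Phi_l$ solve
\[
D_t\Phi_l=0,\qquad\Phi_l(x,l\tau)=x .
\]
Quantities built from $\Phi_l$ are only considered for $|t-l\tau|\leq\tau$. There Proposition
\ref{p:transport} gives $\tn{\nabla\Phi_l-\Id}_N\lesssim\sigma^2$. Set
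$v_{jl}=2\re m(\nabla(k_j\cdot\Phi_l))$. Then $v_{1l},v_{2l}$ is a basis at every point. Denoting
the dual basis by $v^1_l,v^2_l$, we have
\begin{equation}\label{e:frames}
\tn{v_{jl}-v_j}_N\lesssim\sigma^2,\qquad\tn{v^j_l-v^j}_N\lesssim\sigma^2 .
\end{equation}

Fix six smooth $2\pi$-periodic functions $g^{j,i}$, with $j\in\{0,1,2\}$ and $i\in\{0,1\}$,
whose supports are pairwise disjoint and whose squares have average $1$. Define
\[
g_{jl}(x,t)=g^{j,\,l\bmod2}(\mu t+k_0\cdot x).
\]
The functions $\chi_lg_{jl}$ have pairwise disjoint supports, and
\begin{equation}\label{e:g}
\|g_{jl}\|_N\lesssim1,\qquad\|D_tg_{jl}\|_0\lesssim\mu,\qquad\fint g_{jl}^2\,dx=1\quad\text{for all }t .
\end{equation}

\subsection{The amplitudes}
Our unknowns are a vector field $B(x,t)$ and a function $h(t)$. They determine the amplitudes
\begin{equation}\label{e:a}
a_{0l}=\chi_lg_{0l}\sqrt h,\qquad a_{jl}=\chi_lg_{jl}\sqrt{v^j_l\cdot B}\quad(j=1,2).
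\end{equation}
Introduce
\begin{align*}
\cO B&=\sum_l\sum_{j=1,2}\chi_l^2(g_{jl}^2-1)(v^j_l\cdot B)\,v_{jl},&
E&=\sum_l\chi_l^2g_{0l}^2(v_{0l}-v_0),\\
\cE B&=\sum_l\sum_{j=1,2}\chi_l^2\fint g_{jl}^2\,v^j_l\cdot B\,dx,&
Y_1&=h\sum_l\chi_l^2g_{0l}^2\,v_0 .
\end{align*}
Since $\sum_{j=1,2}(v^j_l\cdot B)v_{jl}=B$, the mean flux and the energy of the waves will be
expressed through
\begin{equation}\label{e:F}
F:=\sum_{j,l}a_{jl}^2v_{jl}=B+\cO B+hE+Y_1,\qquad\sum_{j,l}\fint a_{jl}^2\,dx=h+\cE B .
\end{equation}
The field $Y_1$ depends only on $t$ and $k_0\cdot x$, and it is orthogonal to $k_0$. So
$\dv Y_1=0$ whatever $h$ is, which is the reason for using $k_0$ in the profiles.

Grouping the indices $l$ by parity, we see that $\cO B$ is a sum of four terms of the form
appearing in \eqref{e:gain}. Thus \eqref{e:frames} and \eqref{e:g} imply
\begin{equation}\label{e:OE}
\begin{gathered}
\|\cO B\|_N\lesssim\|B\|_N,\qquad\tn{\cG\cO B}_N\lesssim\sigma\tn B_N,\qquad\|E\|_N\lesssim\sigma^2,\\
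\|\cE B\|_0\lesssim\|B\|_0,\qquad\|(\cE B)'\|_0\lesssim\mu\tn B_0 .
\end{gathered}
\end{equation}
For the last bound we used $\frac d{dt}\fint f=\fint D_tf$. Finally, put
\[
B_*=\sigma\delta(v_1+v_2),\qquad\bar e(t)=e(t)-\fint\theta^2\,dx-\tfrac12\delta_{q+2}.
\]
By \eqref{e:I4}, $\frac12c_0\delta\leq\bar e\leq\delta$ when $\lambda_0$ is large.

\begin{lemma}\label{l:fixed}
There are smooth $B$, $h$ and $z$ such that
\begin{gather}
\tn{B-B_*}_N\lesssim\sigma^2\delta,\qquad\tfrac18c_0\delta\leq h\leq\delta,\qquad
\|h'\|_0\lesssim\mu\delta,\qquad\|z\|_N\lesssim\tau\delta,\label{e:Bhz}\\
\|R+F+Lz-B_*-Y_1\|_0\lesssim\sigma^4\delta_{q+2},\label{e:resflux}\\
\Big\|h+\cE B-\fint\nabla\theta\cdot z\,dx-\frac{\bar e}2\Big\|_0\lesssim\sigma^4\delta_{q+2}.\label{e:resenergy}
\end{gather}
Here $F$ stands for the expression $B+\cO B+hE+Y_1$.
\end{lemma}

\begin{proof}
Start from $B^0=0$, $h^0=0$, and define for $0\leq n\leq\Gamma$
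\begin{gather*}
H^n=R+\cO B^n+h^nE,\\
B^{n+1}=B_*-\cG H^n,\qquad h^{n+1}=\frac{\bar e}2+\fint\nabla\theta\cdot\cZ H^n\,dx-\cE B^n .
\end{gather*}
Let $d_n=\tn{B^{n+1}-B^n}_N+\sigma\|h^{n+1}-h^n\|_0$. By \eqref{e:old} and \eqref{e:ZGest},
\[
\tn{B^1-B_*}_N\lesssim\sigma^2\delta,\qquad\|h^1-\bar e/2\|_0\lesssim M\tau\sigma^2\delta=\sigma^5\delta ,
\]
so $d_0\lesssim\sigma\delta$. For $n\geq1$ we have
$H^n-H^{n-1}=\cO(B^n-B^{n-1})+(h^n-h^{n-1})E$. Hence \eqref{e:ZGest} and \eqref{e:OE} give
\begin{align*}
\tn{B^{n+1}-B^n}_N&\lesssim\sigma\tn{B^n-B^{n-1}}_N+\sigma^2\|h^n-h^{n-1}\|_0\lesssim\sigma d_{n-1},\\
\|h^{n+1}-h^n\|_0&\lesssim M\tau\|H^n-H^{n-1}\|_0+\|B^n-B^{n-1}\|_0\lesssim d_{n-1}.
\end{align*}
Therefore $d_n\lesssim\sigma^{n+1}\delta$ for $n\leq\Gamma$. It follows that, for
$1\leq n\leq\Gamma$,
\[
\tn{B^n-B_*}_N\lesssim\sigma^2\delta,\qquad\|h^n-\bar e/2\|_0\lesssim\sigma\delta,\qquad
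\|H^n\|_N\lesssim\sigma\delta .
\]

We take $B=B^\Gamma$, $h=h^\Gamma$ and $z=\cZ H^\Gamma$. By \eqref{e:ZG},
\[
R+F+Lz-B_*-Y_1=B+\cG H^\Gamma-B_*=B^\Gamma-B^{\Gamma+1}.
\]
The function in \eqref{e:resenergy} equals $h^\Gamma-h^{\Gamma+1}$. Both are
$O(\sigma^\Gamma\delta)$, so \eqref{e:resflux} and \eqref{e:resenergy} follow from \eqref{e:Gamma}.

Only the bound on $h'$ remains. We differentiate the three terms defining $h^\Gamma$. By
\eqref{e:trunc} and \eqref{e:P4},
\[
|\bar e'|=\Big|e'+2\fint R\cdot\nabla\theta\,dx\Big|\lesssim\kappa^{-s}+M\delta\lesssim\mu\delta .
\]
Next, $D_t\partial_i\theta=\partial_i\dv R-\partial_iu\cdot\nabla\theta$ and $\lambda^2\delta\leq M^2$, so
$\|D_t\nabla\theta\|_0\lesssim M/\tau$. With \eqref{e:ZGest} this bounds the time derivative of
$\fint\nabla\theta\cdot\cZ H^{\Gamma-1}dx$ by $O(M\delta)$. Finally
$|(\cE B^{\Gamma-1})'|\lesssim\mu\delta$ by \eqref{e:OE}.
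\end{proof}

We fix these $B$, $h$ and $z$. Since $v^j\cdot B_*=\sigma\delta$, estimates \eqref{e:frames} and
\eqref{e:Bhz} give
\begin{equation}\label{e:positive}
\tn{(\sigma\delta)^{-1}v^j_l\cdot B-1}_N\lesssim\sigma\qquad(j=1,2).
\end{equation}
So the amplitudes \eqref{e:a} are well defined and smooth.

\subsection{The perturbations $w$ and $W$}
The first perturbation is $w=\dv z$. We put
\[
\bar\theta=\theta+w,\qquad\bar u=\cT\bar\theta,\qquad\bar D_t=\partial_t+\bar u\cdot\nabla ,
\]
and denote by $\bar L$ the operator \eqref{e:L} associated with $\bar\theta$. The phases of the
second perturbation are carried by $\bar u$:
\[
\bar D_t\bar\Phi_l=0,\quad\bar\Phi_l(x,l\tau)=x,\qquad
\varphi_{jl}=k_j\cdot\bar\Phi_l,\qquad\xi_{jl}=\nabla\varphi_{jl}.
\]
As $\bar\Phi_l-x$ is periodic and $\kappa$ is an integer, $e^{i\kappa\varphi_{jl}}$ is a function
on the torus. Define
\begin{equation}\label{e:W}
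Z=\frac2\kappa\sum_{j,l}a_{jl}\frac{\xi_{jl}}{|\xi_{jl}|^2}\sin(\kappa\varphi_{jl}),\qquad
W=\dv Z=\sum_{j,l}2\re\big(\tilde a_{jl}e^{i\kappa\varphi_{jl}}\big),
\end{equation}
where $\tilde a_{jl}=a_{jl}+(i\kappa)^{-1}\dv\big(a_{jl}\xi_{jl}/|\xi_{jl}|^2\big)$. At most six
terms of these sums are nonzero at any given time.

\subsection{The new scalar and the new flux error}
In the plane we can write $m(\xi)=\nu(\xi)\xi^\perp$, with $\nu$ a smooth scalar function on
$\R^2\setminus\{0\}$. Let
\[
Y_2=\nabla^\perp\sum_{j,l}2\re\Big(\frac{a_{jl}^2\,\nu(\xi_{jl})}{2i\kappa}\,e^{2i\kappa\varphi_{jl}}\Big).
\]
We set $\tilde\theta=\theta+w+W$, $\tilde u=\cT\tilde\theta$ and
\begin{equation}\label{e:Rtilde}
\tilde R=R+Lz+w\,\cT w+\bar LZ+W\,\cT W-B_*-Y_1-Y_2 .
\end{equation}
The last three fields are divergence free. Two applications of Lemma \ref{l:lift} show that
$(\tilde\theta,\tilde R)$ solves \eqref{e:trunc}. Finally we define
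\begin{equation}\label{e:new}
\theta_{q+1}=P\tilde\theta,\qquad
\kappa^{-s}R_{q+1}=P\tilde R+(P\tilde\theta)\,\tilde u-P(\tilde\theta\,\tilde u).
\end{equation}
Observe that $\tilde u=\kappa^{-s}T\theta_{q+1}$. Applying $P$ to the equation for $\tilde\theta$
and returning to the original time variable, we see that $(\theta_{q+1},R_{q+1})$ solves
\eqref{e:relaxed} with the untruncated operator $T$.

\section{Estimates on the perturbation}\label{s:pert}

\begin{lemma}\label{l:w}
We have
\begin{gather}
\|w\|_N\lesssim\sigma^3\delta\delta_q^{-1/2},\qquad\|\nabla\bar\theta\|_N\lesssim M,\qquad
\|\nabla\bar u\|_N\lesssim\sigma^2/\tau,\label{e:w}\\
\|\xi_{jl}-k_j\|_N+\tau\|\bar D_t\xi_{jl}\|_N\lesssim\sigma^2,\label{e:xi}\\
\|\nabla\bar\Phi_l-\nabla\Phi_l\|_0\lesssim\sigma^5\delta/\delta_q .\label{e:flows}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{e:Bhz}, $\|w\|_N\lesssim\lambda\tau\delta=\sigma^3\delta\delta_q^{-1/2}$. Hence
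$\|\nabla w\|_N\lesssim\sigma^3M\delta/\delta_q\leq M$, and \eqref{e:w} follows from \eqref{e:old}
and \eqref{e:T}. Proposition \ref{p:transport} then gives \eqref{e:xi}. The difference of the
two flows vanishes at $t=l\tau$ and satisfies
$\bar D_t(\bar\Phi_l-\Phi_l)=-\cT w\cdot\nabla\Phi_l$. Therefore
\[
\|\nabla\bar\Phi_l-\nabla\Phi_l\|_0\leq\lambda\|\bar\Phi_l-\Phi_l\|_1
\lesssim\lambda\tau\sigma^{-1}\|w\|_1\lesssim\sigma^5\delta/\delta_q .\qedhere
\]
\end{proof}

\begin{lemma}\label{l:W}
We have
\begin{gather}
\|a_{jl}\|_N\lesssim\delta^{1/2},\qquad\|\bar D_ta_{jl}\|_0\lesssim\mu\delta^{1/2},\qquad
\|\tilde a_{jl}-a_{jl}\|_N\lesssim\delta^{1/2}\lambda/\kappa,\label{e:aest}\\
\|\nabla^N(w+W)\|_0\lesssim\delta^{1/2}\kappa^N,\label{e:West}\\
\Big\|\cT W-\sum_{j,l}2\re\big(a_{jl}\,m(\xi_{jl})e^{i\kappa\varphi_{jl}}\big)\Big\|_0
\lesssim\sigma^{-1}\delta^{1/2}\lambda/\kappa .\label{e:TW}
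\end{gather}
\end{lemma}

\begin{proof}
The bounds $\|a_{jl}\|_N\lesssim\delta^{1/2}$ and $\|D_ta_{jl}\|_0\lesssim\mu\delta^{1/2}$ follow
from \eqref{e:g}, \eqref{e:Bhz} and \eqref{e:positive}. The difference
$\bar D_ta_{jl}-D_ta_{jl}=\cT w\cdot\nabla a_{jl}$ is $O(M\delta^{1/2})$ by \eqref{e:T} and
\eqref{e:w}. The last bound in \eqref{e:aest} is a consequence of \eqref{e:xi}. Since
$\lambda\leq\kappa$ and $\delta\leq\delta_q$, we obtain \eqref{e:West} from \eqref{e:W} and
\eqref{e:w}.

For \eqref{e:TW} we drop the indices and let $f=\tilde ae^{i\kappa\varphi}$. Fix
$\psi\in C_c^\infty(\R^2\setminus\{0\})$ equal to $1$ on the balls $B_{1/2}(k_j)$, which contain the
values of $\xi$. Since $\kappa/\Lambda\leq2\sigma$, we have $p(\zeta/\Lambda)=1$ on the support of
$\psi(\zeta/\kappa)$. In the notation of Proposition \ref{p:wave}, homogeneity then gives
\[
\cT f=(m\psi)(D/\kappa)f+\cT\big(f-\psi(D/\kappa)f\big).
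\]
By Proposition \ref{p:wave}(i), the first term is $m(\xi)f+O(\delta^{1/2}\lambda/\kappa)$, and
$f-\psi(D/\kappa)f=O(\delta^{1/2}\lambda/\kappa)$. We conclude by \eqref{e:T} and \eqref{e:aest},
recalling that $\cT$ commutes with complex conjugation.
\end{proof}

\begin{lemma}\label{l:P}
We have
\[
\|(P\tilde\theta)\tilde u-P(\tilde\theta\tilde u)\|_0+\|(P\tilde\theta)^2-\tilde\theta^2\|_0
\lesssim\sigma^4\delta_{q+2}.
\]
\end{lemma}

\begin{proof}
By \eqref{e:old}, \eqref{e:West} and $\delta^{1/2}\leq M\leq\lambda$, we have
$\|\nabla^N\tilde\theta\|_0\lesssim\lambda\kappa^N$. Hence
$\|\nabla^N\tilde u\|_0\lesssim\sigma^{-1}\lambda\kappa^N$. Write
\[
(P\tilde\theta)\tilde u-P(\tilde\theta\tilde u)
=(P\tilde\theta-\tilde\theta)\tilde u+(\Id-P)(\tilde\theta\tilde u).
\]
Proposition \ref{p:mult} with $N=\Gamma$ bounds both norms in the statement by a multiple of
$\sigma^{-1}\lambda^2(\kappa/\Lambda)^\Gamma\lesssim\sigma^{\Gamma-1}\lambda^2$. Now use
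\eqref{e:Gamma}.
\end{proof}

\section{Estimates on the energy}\label{s:energy}

\begin{lemma}\label{l:energy}
For all $t$,
\[
\Big|e(t)-\fint\theta_{q+1}^2\,dx-\tfrac12\delta_{q+2}\Big|\lesssim\sigma^4\delta_{q+2}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{l:P} we may replace $\theta_{q+1}$ by $\tilde\theta$. Since $w=\dv z$,
\[
\fint\tilde\theta^2=\fint\theta^2-2\fint\nabla\theta\cdot z+\fint w^2+2\fint\bar\theta W+\fint W^2 .
\]
By \eqref{e:w} and \eqref{e:P1}, $\fint w^2\lesssim\sigma^5\delta_{q+2}$. Proposition
\ref{p:wave}(ii) and \eqref{e:Gamma} give
\[
\Big|\fint\bar\theta W\Big|\lesssim M(\lambda/\kappa)^\Gamma\leq\sigma^4\delta_{q+2}.
\]
The amplitudes have disjoint supports, so \eqref{e:W} and \eqref{e:aest} yield
\[
W^2=\sum_{j,l}2a_{jl}^2\big(1+\cos(2\kappa\varphi_{jl})\big)+O(\delta\lambda/\kappa).
\]
The oscillating terms have average $O(\delta\lambda/\kappa)$, again by Proposition
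\ref{p:wave}(ii). Using \eqref{e:F} and \eqref{e:P2}, and then \eqref{e:resenergy}, we arrive at
\begin{align*}
\fint\tilde\theta^2&=\fint\theta^2+2\Big(h+\cE B-\fint\nabla\theta\cdot z\Big)+O(\sigma^4\delta_{q+2})\\
&=\fint\theta^2+\bar e+O(\sigma^4\delta_{q+2}).
\end{align*}
By the definition of $\bar e$, this is the claim.
\end{proof}

\section{Estimates on the flux error}\label{s:flux}

\begin{proposition}\label{p:R}
We have
\[
\kappa^{-s}\|R_{q+1}\|_0\lesssim\sigma^4\delta_{q+2}
+\sigma^{-5}\delta_q^{1/2}\delta^{1/2}\lambda/\Lambda .
\]
\end{proposition}

\begin{proof}
In view of \eqref{e:new}, Lemma \ref{l:P} and the boundedness of $P$, it suffices to estimate
$\tilde R$. Let $\bar F=\sum_{j,l}2a_{jl}^2\re m(\xi_{jl})$, and split \eqref{e:Rtilde} as
$\tilde R=R^0+\dots+R^4$, where
\begin{gather*}
R^0=R+F+Lz-B_*-Y_1,\qquad R^1=w\,\cT w,\qquad R^2=\bar F-F,\\
R^3=W\,\cT W-\bar F-Y_2,\qquad R^4=\bar LZ .
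\end{gather*}

\smallskip\noindent{\bf The terms $R^0$, $R^1$ and $R^2$.}
The first is controlled by \eqref{e:resflux}. By \eqref{e:T}, \eqref{e:w}, \eqref{e:flows} and
\eqref{e:P1},
\[
\|R^1\|_0+\|R^2\|_0\lesssim\sigma^{-1}\|w\|_0^2+\delta\sup_l\|\nabla\bar\Phi_l-\nabla\Phi_l\|_0
\lesssim\sigma^5\delta^2/\delta_q\leq\sigma^4\delta_{q+2}.
\]

\smallskip\noindent{\bf The oscillation term $R^3$.}
We multiply $W=\sum2a_{jl}\cos(\kappa\varphi_{jl})+O(\delta^{1/2}\lambda/\kappa)$ by the expansion
\eqref{e:TW}. Products of different amplitudes vanish, and so
\[
W\,\cT W=\bar F+\sum_{j,l}2\re\big(a_{jl}^2\,m(\xi_{jl})e^{2i\kappa\varphi_{jl}}\big)
+O(\sigma^{-1}\delta\lambda/\kappa).
\]
The sum is exactly the part of $Y_2$ in which $\nabla^\perp$ falls on the exponentials. The rest
of $Y_2$ is $O(\delta\lambda/\kappa)$. By \eqref{e:P2}, $\|R^3\|_0\lesssim\sigma^8\delta_{q+2}$.

\smallskip\noindent{\bf The transport term $R^4$.}
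Since $\bar D_t\varphi_{jl}=0$, the derivative $\bar D_t$ does not act on the oscillating factors
of $Z$. Thus \eqref{e:xi} and \eqref{e:aest} give
$\|\bar D_tZ\|_0\lesssim\mu\delta^{1/2}/\kappa$. By \eqref{e:T} and \eqref{e:w}, the other terms of
$\bar LZ$ are bounded by a multiple of $\sigma^2\tau^{-1}\|Z\|_0$, and
$\|Z\|_0\lesssim\delta^{1/2}/\kappa$. Hence
\[
\|R^4\|_0\lesssim\mu\delta^{1/2}/\kappa\leq\sigma^{-5}\delta_q^{1/2}\delta^{1/2}\lambda/\Lambda .\qedhere
\]
\end{proof}

\section{Conclusion of the proof}\label{s:conclusion}

\begin{proof}[Proof of Proposition \ref{p:iterate}]
The pair $(0,0)$ satisfies \eqref{e:I1}--\eqref{e:I4} for $q=0$. Given $(\theta_q,R_q)$, we define
$(\theta_{q+1},R_{q+1})$ by \eqref{e:new} and return to the original time variable. We already
know that this pair solves \eqref{e:relaxed}. Each condition below holds once $\sigma_q$, or
another fixed negative power of $\lambda_q$, is smaller than a constant independent of $q$. So a
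single large $\lambda_0$ works for all $q$.

\smallskip\noindent{\bf Fourier support.}
The functions $P\tilde\theta$, $\tilde u$, $P\tilde R$ and $P(\tilde\theta\tilde u)$ have frequencies
in $B_{\Lambda/2}$, and the perturbations are divergences. This gives \eqref{e:I1}.

\smallskip\noindent{\bf The increment.}
Since $\theta_{q+1}-\theta_q=P(w+W)$, estimate \eqref{e:increment} follows from \eqref{e:West}.
Consequently
\[
\|\nabla\theta_{q+1}\|_0\leq\lambda_q^{1-\beta}+2C\sigma_q\lambda_{q+1}^{1-\beta}
\leq\lambda_{q+1}^{1-\beta},
\]
which is \eqref{e:I2}.

\smallskip\noindent{\bf The flux error.}
We have $\kappa_q\leq\lambda_{q+1}\leq\kappa_{q+1}$ and
$\kappa_{q+1}^s\geq\sigma_q^{bs}\lambda_{q+2}^s\geq\sigma_q\lambda_{q+2}^s$. Proposition \ref{p:R}
and \eqref{e:P3} therefore give
\[
\|R_{q+1}\|_0\lesssim\sigma_q^4\delta_{q+2}\kappa_q^s+\sigma_q^5\delta_{q+2}\lambda_{q+2}^s
\lesssim\sigma_q^4\delta_{q+2}\kappa_{q+1}^s .
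\]
As $\sigma_{q+1}^2=\sigma_q^{2b}\geq\sigma_q^3$, we obtain \eqref{e:I3}.

\smallskip\noindent{\bf The energy.}
By Lemma \ref{l:energy}, $e-\fint\theta_{q+1}^2$ lies between $\frac14\delta_{q+2}$ and
$\delta_{q+2}$. Since $c_0\leq\frac14$, this implies \eqref{e:I4} and closes the induction.
\end{proof}

\appendix

\section{Fourier multipliers}

\begin{proposition}\label{p:mult}
Let $m$ have order $s\geq0$, let $\Lambda\geq2$, and let $P$ be as in Section \ref{s:prelim}. Then
\begin{gather*}
\|Pf\|_0\lesssim\|f\|_0,\qquad\|f-Pf\|_0\lesssim\Lambda^{-N}\|\nabla^Nf\|_0,\\
\|TPf\|_0\lesssim\Lambda^s\log\Lambda\,\|f\|_0 .
\end{gather*}
\end{proposition}

\begin{proof}
The operator $P$ is the convolution with a rescaled Schwartz function of integral $1$, whose
other moments all vanish. This gives the first two bounds, the second by Taylor's formula. For
the third, split the symbol $m(\zeta)p(\zeta/\Lambda)$ on $|\zeta|\geq1$ into $O(\log\Lambda)$ smooth
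dyadic pieces. By scaling, the kernel of the piece at $|\zeta|\sim2^j$ has $L^1$ norm $O(2^{js})$.
\end{proof}

The same dyadic bound and the Littlewood--Paley description of H\"older spaces show that
$T:C^\alpha(\T^d)\to C^{\alpha-s}(\T^d)$ is bounded for $0\leq s<\alpha<1$.

\section{Transport equations}

Here the norms are those of \eqref{e:norm}, taken over the interval $|t-t_0|\leq3\tau$.

\begin{proposition}\label{p:transport}
Let $v$ be a smooth periodic vector field with $\tau\|\nabla v\|_N\lesssim\sigma^2\leq1$ for all
$N$. Let $\mathcal A(t)$ be a smooth family of linear operators with
$\tau\|\mathcal Af\|_N\lesssim\|f\|_N$ at each time and for all $N$. Then, for smooth $g$ and smooth
data at $t_0$, the equation $\partial_tf+v\cdot\nabla f+\mathcal Af=g$ has a unique smooth solution,
and
\[
\|f\|_N\lesssim\|f(t_0)\|_N+\tau\|g\|_N .
\]
If $(\partial_t+v\cdot\nabla)\Phi=0$ and $\Phi(x,t_0)=x$, then
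\[
\|\nabla\Phi-\Id\|_N+\tau\|(\partial_t+v\cdot\nabla)\nabla\Phi\|_N\lesssim\sigma^2 .
\]
\end{proposition}

\begin{proof}
For $j\leq N$, the commutator $\lambda^{-j}[\nabla^j,v\cdot\nabla]f$ is a sum of terms
\[
(\lambda^{1-i}\nabla^iv)(\lambda^{i-1-j}\nabla^{j-i+1}f),\qquad1\leq i\leq j .
\]
It is therefore $O(\tau^{-1}\|f(t)\|_N)$. Integration along characteristics and Gronwall's
inequality give the first estimate. The same argument shows that the Picard iteration in
$\mathcal A$ converges in every $C^N$. For the last claim, apply the first estimate to
$f=\nabla\Phi-\Id$, which vanishes at $t_0$ and solves
$(\partial_t+v\cdot\nabla)f+f\nabla v=-\nabla v$.
\end{proof}

\section{The commutator of Constantin, E and Titi}\label{s:CET}

Let $\varrho\geq0$ be a smooth kernel of integral $1$ supported in the unit ball. Put
$\varrho_\eps=\eps^{-d}\varrho(\cdot/\eps)$ and $f_\eps=f*\varrho_\eps$. The following estimate goes
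back to \cite{CET}.

\begin{proposition}\label{p:CET}
For $0<\alpha,\gamma<1$ and $j=0,1$,
\[
\|\nabla^j((fg)_\eps-f_\eps g_\eps)\|_0\leq C\eps^{\gamma+\alpha-j}\|f\|_{C^\gamma}\|g\|_{C^\alpha}.
\]
\end{proposition}

\begin{proof}
The value of $(fg)_\eps-f_\eps g_\eps$ at $x$ is
\[
\frac12\iint\varrho_\eps(x-y)\varrho_\eps(x-y')\,(f(y)-f(y'))\,(g(y)-g(y'))\,dy\,dy',
\]
and a derivative in $x$ acts only on the kernels.
\end{proof}

\section{Oscillating waves}

For $n\in C_c^\infty(\R^2)$ we denote by $n(D/\kappa)$ the operator with symbol $n(\zeta/\kappa)$.
Part (i) below is a simple form of the microlocal lemma of \cite{IV}.

\begin{proposition}\label{p:wave}
Let $\varphi$ be smooth and real, with $e^{i\kappa\varphi}$ periodic, $|\nabla\varphi|\geq\frac12$ and
$\|\nabla\varphi\|_N\lesssim1$ for all $N$. Then, for smooth periodic $A$,
\begin{itemize}
\item[(i)] $\|n(D/\kappa)(Ae^{i\kappa\varphi})-n(\nabla\varphi)Ae^{i\kappa\varphi}\|_0
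\lesssim(\lambda/\kappa)\|A\|_1$, with a constant depending on $n$;
\item[(ii)] $\big|\fint Ae^{i\kappa\varphi}\,dx\big|\lesssim(\lambda/\kappa)^N\|A\|_N$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $n(\zeta)=\int K(y)e^{-i\zeta\cdot y}\,dy$, with $K$ a Schwartz function. Then
\[
n(D/\kappa)(Ae^{i\kappa\varphi})(x)=e^{i\kappa\varphi(x)}\int K(y)\,A(x-y/\kappa)\,
e^{i\kappa(\varphi(x-y/\kappa)-\varphi(x))}\,dy .
\]
Now $A(x-y/\kappa)=A(x)+O(\|A\|_1|y|\lambda/\kappa)$ and
\[
\kappa(\varphi(x-y/\kappa)-\varphi(x))=-\nabla\varphi(x)\cdot y+O(|y|^2\lambda/\kappa),
\]
which gives (i). For (ii), integrate by parts $N$ times, using
$e^{i\kappa\varphi}=(i\kappa|\nabla\varphi|^2)^{-1}\nabla\varphi\cdot\nabla e^{i\kappa\varphi}$.
\end{proof}

\end{document}
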